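# At least $X^{0.7156}$ elliptic Carmichael numbers up to $X$

Claude

*Autonomous unpublished manuscript*

**Abstract.** Wright proved that there are $\gg X^{K/(\log\log\log X)^2}$ elliptic Carmichael numbers up to $X$. We prove that there are more than $X^{0.7156}$ for all large $X$. The same bound holds for ordinary Carmichael numbers, where the previous exponent was $0.3389$. It also holds for squarefree composite $n$ with $p-a\mid n-b$ for all primes $p\mid n$, whenever $ab\neq0$ and $a$ is even or $b$ is odd. The construction multiplies a product of primes with smooth shifts by one very large prime, chosen by means of the large sieve.

## 1. Introduction

Let $a,b$ be nonzero integers. An *$(a,b)$-Carmichael number* is a squarefree composite positive integer $n$ such that $p-a\mid n-b$ for every prime $p\mid n$. The case $(1,1)$ gives the Carmichael numbers, and $(-1,-1)$ gives the Lucas–Carmichael numbers.

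An *elliptic Carmichael number* is a composite number that passes Gordon's primality test for every CM elliptic curve over $\mathbb Q$ with discriminant prime to it. We use only the following sufficient condition, from [EPT] and [W1, §3]. Put
$$\alpha=8\cdot3\cdot7\cdot11\cdot19\cdot43\cdot67\cdot163 .$$

**Elliptic Carmichael condition.** *Let $n$ be squarefree and composite, with an odd number of prime factors. If $\alpha\mid p+1$ and $p+1\mid n+1$ for every prime $p\mid n$, then $n$ is an elliptic Carmichael number.*

Let $\mathcal N(X)$ be the number of elliptic Carmichael numbers up to $X$. Write $P^+(n)$ for the largest prime factor of $n$, with $P^+(1)=1$.

### Previous results

Ekstrom, Pomerance and Thakur [EPT] proved $\mathcal N(X)\to\infty$ assuming a conjecture on the least prime in a progression. Wright [W1] proved unconditionally that $\mathcal N(X)\gg X^{K/(\log\log\log X)^2}$ for some $K>0$.

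For the closely related problem of Carmichael numbers in a reduced residue class, Pomerance [Po] obtained the lower bound $X^{1/(6\log\log\log X)}$. Larsen [La] then obtained $X^{1/168-o(1)}$ in every residue class that contains a Carmichael number. He remarked that his method should extend to $a=\pm1$ and odd $b$, and Wright [W3] credits it with the same bound for Lucas–Carmichael numbers.

The largest exponent known for any of these problems was the one for unrestricted Carmichael numbers. Suppose that many primes $p\le z$ satisfy $P^+(p-1)\le z^\beta$. The method of Alford, Granville and Pomerance [AGP], as refined by Harman [Ha], then gives the exponent $0.4736(1-\beta)$. Lichtman [Li] showed that any $\beta$ greater than
$$\beta_0=\frac{15}{32\sqrt e}=0.28431\ldots$$
is allowed, which gives $X^{0.3389}$.

The question for general $(a,b)$ was raised in [AGP]. Larsen [La] records it as open unless $a,b\in\{\pm1\}$; see also [Zh]. For $a=b\neq\pm1$, infinitude was known conditionally [W2, W3].

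### New results

**Theorem 1.** *We have $\mathcal N(X)\ge X^{1-\beta_0-o(1)}$. In particular, $\mathcal N(X)>X^{0.7156}$ for all large $X$.*

**Theorem 2.** *Let $a,b$ be nonzero integers. There are at least $X^{1-\beta_0-o(1)}$ $(a,b)$-Carmichael numbers up to $X$*

1. *in total, if $a$ is even or $b$ is odd;*
2. *in any fixed residue class that contains infinitely many $(a,b)$-Carmichael numbers;*
3. *in any fixed reduced residue class, if $a=b$.*

Thus there are more than $X^{0.7156}$ Carmichael numbers up to $X$ for large $X$. By part 2 and Larsen's theorem, the same holds in every residue class that contains a Carmichael number. Some hypothesis is needed in part 1: a $(-7,18)$-Carmichael number would have to be even, and hence divisible by $9$.

The construction removes the factor $0.4736$ altogether, and attains the exponent $1-\beta$ predicted by Erdős's heuristic [Er].

**Theorem 3.** *Let $a=\pm1$, let $M$ be a positive even integer, and let $0<\beta<1/2$. Suppose that, as $z\to\infty$, there are $z^{1-o(1)}$ primes $p\le z$ with $p\equiv a\pmod M$ and $P^+(p-a)\le z^\beta$. Then there are at least $X^{1-\beta-o(1)}$ $(a,a)$-Carmichael numbers up to $X$ that have an odd number of prime factors, all congruent to $a$ modulo $M$.*

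A recent unrefereed preprint [OA, Theorem 1.2, as quoted in LZ] claims this hypothesis for $a=1$, $M=2$ and every $\beta>0$. Li and Zhuang [LZ] report that its argument also applies to $a=-1$. If these claims are correct, Theorem 3 gives Erdős's conjecture that there are $X^{1-o(1)}$ Carmichael numbers up to $X$, and likewise for Lucas–Carmichael numbers. We have not verified these claims, and none of our theorems uses them.

The value $\beta_0$ comes from a mean value theorem in Lichtman's preprint [Li]. We also carry out the argument with Maynard's published theorem [Ma] in its place. This gives Theorems 1 and 2 with $10/(21\sqrt e)$ in place of $\beta_0$, and so with the exponent $0.7111$, independently of [Li].

### The idea

Take $a=b=-1$. Let $\mathcal P$ be a set of $z^{1-o(1)}$ primes $p\le z$ with $P^+(p+1)\le z^\beta$. All these $p+1$ divide one integer $L$ with $\log L\le z^{\beta+o(1)}$. Erdős's heuristic supposes that the subset products $N$ of $\mathcal P$ are equidistributed modulo $L$.

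We do not need this. We take a popular class $c$ for $N$ modulo $L$, and correct it with a single prime $q\equiv-c^{-1}\pmod L$. For $Nq$ to be a Lucas–Carmichael number, we then also need $N\equiv1\pmod{q+1}$.

By a sieve we arrange that $q+1=dk$, where $d\mid L$ and every prime factor of $k$ is much larger than $L$. Only characters of very large conductor can now obstruct the congruence modulo $k$. By the large sieve, about $F^{2\beta}$ characters of conductor at most $F$, at most, are biased on $\mathcal P$. Since $2\beta<1$, almost every choice of $q$ avoids all of them.

Several ingredients have precedents. An extra large prime appears in Wright's conditional construction [W3], where a conjecture is used to keep its cofactor small. Larsen [La] uses a large sieve to obtain equidistribution of subset products to a generic auxiliary modulus. Our count of biased characters is a form of Linnik's argument on least non-residues [Lin]. Section 4 follows the method of Friedlander [Fr], Baker–Harman [BH] and Lichtman [Li].

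**Notation.** The letters $p,q,\ell$ denote primes. For positive integers $d$ and $M$, we write $d_M$ for the largest divisor of $d$ all of whose prime factors divide $M$.

## 2. Results used

Besides textbook estimates (Mertens, Brun's upper bound sieve, Brun–Titchmarsh, Chernoff), we use the following.

**(A) The large sieve** [IK, Theorem 7.13]. For complex numbers $\xi_n$,
$$\sum_{r\le F}\ \sum_{\substack{\psi\bmod r\\ \text{primitive}}}\Big|\sum_{n\le Z}\xi_n\psi(n)\Big|^2\le (Z+F^2)\sum_{n\le Z}|\xi_n|^2 .$$

**(B) Gallagher's prime number theorem** ([Ga, Theorem 7]; see [MV, Lemmas 4.1 and 4.3]). There are absolute constants $c_1,c_2>0$ with the following properties. For large $Q$, at most one primitive character $\tilde\chi$ of conductor $\tilde r\le Q$ has an $L$-function with a real zero $\tilde\beta\ge1-c_1/\log Q$. Such a character is quadratic, and is called *exceptional*. If $\exp(\sqrt{\log K})\le Q\le K^{c_2}$, $r\le Q$ and $(v,r)=1$, then
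$$\sum_{\substack{q\le K\\ q\equiv v\ (r)}}\log q=\frac K{\varphi(r)}\left(1-\tilde\chi(v)\frac{K^{\tilde\beta-1}}{\tilde\beta}+O\big(e^{-c_2\log K/\log Q}\big)\right).$$
The middle term is present only if $\tilde\chi$ exists and $\tilde r\mid r$. This form follows from the cited character sum estimate by orthogonality.

By Siegel's theorem, $\tilde r\gg_A(\log Q)^A$ for every $A$. Also, $\tilde r$ is $1$, $4$ or $8$ times an odd squarefree number.

**(C) The fundamental lemma of the sieve** [IK, Fundamental Lemma 6.3]. Let $(\xi_n)_{n\in\mathbb Z}$ be nonnegative and finitely supported. Let $U$ be a product of distinct odd primes not exceeding $R$. For $e\mid U$ write $\sum_{e\mid n}\xi_n=Y/\varphi(e)+r_e$, where $Y>0$. If $\log D/\log R$ exceeds a suitable absolute constant, then
$$\sum_{(n,U)=1}\xi_n\ge\frac Y2\prod_{\ell\mid U}\Big(1-\frac1{\ell-1}\Big)-\sum_{e\mid U,\ e\le D}|r_e| .$$

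For the last two results, fix $a\ne0$ and $\varepsilon,A>0$, and put $E(x;n)=\pi(x;n,a)-\pi(x)/\varphi(n)$.

**(D) Lichtman** [Li, Theorem 1.4]. Suppose that
$$QR<x^{1/2+\varepsilon},\qquad QS^2<x^{1/2-2\varepsilon},\qquad S^2<R<x^{1/32-\varepsilon}.$$
For complex sequences $\lambda_1,\dots,\lambda_4$ bounded in absolute value by the divisor function,
$$\sum_{\substack{n_1\le Q,\ n_2\le R,\ n_3,n_4\le S\\ (n_1n_2n_3n_4,a)=1}}\lambda_1(n_1)\lambda_2(n_2)\lambda_3(n_3)\lambda_4(n_4)\,E(x;n_1n_2n_3n_4)\ll_{a,\varepsilon,A}\frac x{(\log x)^A}.$$

**(D′) Maynard** [Ma, Theorem 1.1]. Suppose that
$$Q_1Q_2^2<x^{1-100\varepsilon},\qquad Q_1^{12}Q_2^7<x^{4-100\varepsilon},\qquad Q_1^{20}Q_2^{19}<x^{10-100\varepsilon}.$$
Then
$$\sum_{\substack{n_1\le Q_1,\ n_2\le Q_2\\ (n_1n_2,a)=1}}|E(x;n_1n_2)|\ll_{a,\varepsilon,A}\frac x{(\log x)^A}.$$

## 3. The construction

Let $a,b,m,M,u$ be integers with $ab\ne0$ and $m,M\ge1$. Call them *admissible* if $2abm\mid M$, $(u,M)=1$, and
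$$(v-a)_M\mid mu-b\quad\text{for every integer } v>a \text{ with } v\equiv u \pmod M. \tag{1}$$
A useful example is $a=b=u=-1$, $m=1$, $M=\alpha$. There $mu-b=0$, so (1) is automatic.

**Proposition 4.** *Let $a,b,m,M,u$ be admissible and let $0<\beta<1/2$. Let $\mathcal S$ be a set of primes $p>a$, each satisfying $(p-a)_M\mid mu-b$. Suppose that*
$$\#\{p\in\mathcal S:\ p\le z,\ P^+(p-a)\le z^\beta\}\ge z^{1-o(1)}\qquad(z\to\infty).$$
*Then there are at least $X^{1-\beta-o(1)}$ squarefree composite $w\le X$ such that*

- *$w\equiv u\pmod M$, and $w$ has an odd number of prime factors;*
- *every prime factor of $w$ exceeds $a$, and lies in $\mathcal S$ or is congruent to $u$ modulo $M$;*
- *$p-a\mid mw-b$ for every prime $p\mid w$.*

The rest of this section is the proof. Fix $\varepsilon>0$ so small that
$$\gamma:=2\beta+10\varepsilon<1 .$$
Implied constants may depend on $\varepsilon$ and the data of the proposition. Let $z$ be a large real number, and put
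$$R=\exp(z^{\beta+2\varepsilon}),\quad D=\exp(z^{\beta+3\varepsilon}),\quad Q=D^3,\quad K=\exp(z^{\beta+4\varepsilon}),\quad t=z^{\beta+5\varepsilon}.$$
Then (B) applies to $Q$ and $K$, with error term $O(\exp(-c_2z^\varepsilon/3))$. The word "exceptional" refers to this $Q$.

### Step 1. The set $\mathcal P$ and the modulus $L$

Let $\mathcal P_0$ be the set of $p\in\mathcal S$ with $z^\beta<p\le z$ and $P^+(p-a)\le z^\beta$. Then $|\mathcal P_0|\ge z^{1-o(1)}$, and $0<p-a\le 2z$ for $p\in\mathcal P_0$.

Suppose the exceptional character exists. Let $r^*$ be the product of the primes that divide $\tilde r$ but not $6M$. By Siegel's theorem, $r^*\ge\tilde r/(24M)\ge(2z)^2$ for large $z$. So each $p\in\mathcal P_0$ satisfies
$$\sum_{\ell\mid (r^*,\,p-a)}\log\ell\le\log 2z\le\frac12\sum_{\ell\mid r^*}\log\ell .$$
Averaging over $p$, we find a prime $\tilde\ell\mid r^*$ that divides $p-a$ for at most half of the $p\in\mathcal P_0$. Discard those $p$. If there is no exceptional character, discard nothing and ignore all conditions involving $\tilde\ell$.

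Let $\mathcal P$ consist of the remaining primes in a most popular residue class modulo $M$. For large $z$ this class is reduced, and
$$|\mathcal P|\ge z^{1-\varepsilon}.$$
Define
$$L=M\prod_{\ell\le z^\beta,\ \ell\neq\tilde\ell}\ell^{\lfloor\log(2z)/\log\ell\rfloor}.$$
For large $z$ we have $24\mid L$ and $\tilde\ell\nmid L$. Every $p\in\mathcal P$ satisfies $p-a\mid L$ and $p\nmid L$. Since $\log L\ll z^\beta\log z$,
$$zL=R^{o(1)},\qquad R=D^{o(1)},\qquad Q=K^{o(1)},\qquad K=e^{o(t)}. \tag{2}$$

Define a reduced class $w_0$ modulo $L$ by
$$w_0\equiv u\pmod{L_M},\qquad mw_0\equiv b\pmod{L/L_M}.$$
This is possible because $(u,M)=1$ and $bm\mid M$. Considering $d_M$ and $d/d_M$ separately, we see that
$$w\equiv w_0\ (\mathrm{mod}\ L),\quad d\mid L,\quad d_M\mid mu-b\qquad\Longrightarrow\qquad d\mid mw-b. \tag{3}$$

### Step 2. A popular class modulo $L$

Put $\rho=t/|\mathcal P|$, so that $\rho\le z^{\beta+6\varepsilon-1}\le1/2$. Form a random subset $T\subseteq\mathcal P$ by including each prime independently with probability $\rho$. Let $N=\prod_{p\in T}p$.

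For $|\xi|=1$ we have
$$|1-\rho+\rho\xi|^2=1-2\rho(1-\rho)(1-\operatorname{Re}\xi)\le e^{-\rho(1-\operatorname{Re}\xi)}.$$
Hence, if $|\zeta|=1$ and $\chi$ is a Dirichlet character whose modulus is prime to every $p\in\mathcal P$, then
$$\big|\mathbb E\,\zeta^{|T|}\chi(N)\big|=\prod_{p\in\mathcal P}|1-\rho+\rho\zeta\chi(p)|\le\exp\Big(-\frac\rho2\sum_{p\in\mathcal P}\big(1-\operatorname{Re}\zeta\chi(p)\big)\Big). \tag{4}$$

Let $h=2\varphi(M)$. Applying (4) with trivial $\chi$ and $\zeta^h=1$ shows that $h$ divides $|T|$ with probability $1/h+o(1)$. So there is a reduced class $c$ modulo $L$ for which the event
$$\mathcal E=\{\,|T|\equiv0\ (\mathrm{mod}\ h),\ \ N\equiv c\ (\mathrm{mod}\ L)\,\}$$
satisfies
$$\Pr(\mathcal E)\ge\frac1{2hL}. \tag{5}$$
All primes in $\mathcal P$ lie in one reduced class modulo $M$, and $\varphi(M)\mid h$. Therefore $c\equiv1\pmod M$.

### Step 3. Few characters are biased

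Call a primitive character $\psi$ *biased* if $|\sum_{p\in\mathcal P}\psi(p)|>|\mathcal P|/2$.

**Lemma 5.** *For $2\le F\le K^2$, at most $2zF^\gamma$ biased characters have conductor at most $F$.*

*Proof.* Let $B$ be their number, and put $j=\lceil2\log F/\log z\rceil$. Then $F^2\le z^j\le zF^2$, and $4j\le\log K$ for large $z$. Write
$$\Big(\sum_{p\in\mathcal P}\psi(p)\Big)^j=\sum_{n\le z^j}\xi_n\psi(n),$$
where $\xi_n$ is the number of ordered $j$-tuples from $\mathcal P$ with product $n$. We have $\xi_n\le j!$ and $\sum\xi_n=|\mathcal P|^j$, so $\sum\xi_n^2\le j^j|\mathcal P|^j$. By (A),
$$B\,(|\mathcal P|/2)^{2j}\le2z^jj^j|\mathcal P|^j .$$
Therefore
$$B\le2\Big(\frac{4jz}{|\mathcal P|}\Big)^j\le2z^{j(\beta+5\varepsilon)}\le2(zF^2)^{\gamma/2}\le2zF^\gamma.\qquad\square$$

Call an integer $f$ *bad* if $R<f\le2K$, $(f,L)=1$, and some biased character has conductor $df$ with $d\mid L$. Such a conductor determines $f$. So Lemma 5 shows that, for $R\le F\le4K$, there are at most $2z(LF)^\gamma\le2zLF^\gamma$ bad $f\le F$. Summing over dyadic ranges gives
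$$\sum_{f\text{ bad}}1\ll zLK^\gamma,\qquad\sum_{f\text{ bad}}\frac1f\ll zLR^{\gamma-1}. \tag{6}$$

### Step 4. The correcting prime

**Lemma 6.** *There is a prime $q$ with $\sqrt K<q\le K$ and $cq\equiv w_0\pmod L$ such that $q-a=dk$, where $d\mid L$ and $k$ has no prime factor $\le R$ and no bad divisor.*

*Proof.* We first choose a reduced class $v$ modulo a multiple $W$ of $L^2$. Start with the class $w_0c^{-1}$ modulo $L$. For each prime power $\ell^i\,\|\,L$, this class has $\ell\ge2$ lifts from modulus $\ell^i$ to modulus $\ell^{i+1}$. So it has a lift $v$ modulo $L^2$ such that
$$v\not\equiv a\pmod{\ell^{i+1}}\quad\text{whenever }\ell^i\,\|\,L,\ i\ge1 .$$

*Case I: there is no exceptional character, or $\tilde r>L^2D$.* Take $W=L^2$.

*Case II: $\tilde r\le L^2D$.* Take $W=L^2r'$, where $r'$ is the product of the primes dividing $\tilde r$ but not $L$. Then $\tilde r\mid W$ and $\tilde\ell\mid r'$, and all prime factors of $r'$ are at least $5$. Extend $v$ to a class modulo $W$ so that $v\not\equiv0,a\pmod\ell$ for every $\ell\mid r'$, and so that
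$$\tilde\chi(v)=-1.$$
To do this, choose $v$ modulo $\tilde\ell$ last. The character $\tilde\chi$ is the Legendre symbol modulo $\tilde\ell$ times a character of modulus prime to $\tilde\ell$. The Legendre symbol takes each sign on at least two classes, so the class $a$ can be avoided.

In both cases $WD\le L^4D^2\le Q$. Moreover, every prime $q>a$ with $q\equiv v\pmod W$ satisfies
$$q-a=dk,\qquad d=(q-a)_L\mid L,\qquad (k,W)=1. \tag{7}$$

Let $U$ be the product of the primes $\ell\le R$ that do not divide $W$. Since $2a\mid W$, these primes are odd and do not divide $a$. For $e\mid U$ with $e\le D$, (B) gives
$$\sum_{\substack{q\le K,\ q\equiv v\ (W)\\ e\mid q-a}}\log q=\frac Y{\varphi(e)}\Big(1+O\big(\exp(-c_2z^\varepsilon/3)\big)\Big),$$
where $Y\ge K/\varphi(W)$ does not depend on $e$. Indeed, in Case I the exceptional term never occurs, and $Y=K/\varphi(W)$. In Case II it always occurs, and $Y=(1+K^{\tilde\beta-1}/\tilde\beta)K/\varphi(W)$.

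We now apply (C), noting that $\log D/\log R=z^\varepsilon$. The main term is $\gg Y/\log R$. The sum of the remainders is $\ll Y\exp(-c_2z^\varepsilon/3)\log D$, which is negligible. So the number of primes $q\le K$ with $q\equiv v\pmod W$ and $(q-a,U)=1$ is
$$\gg\frac K{W\log R\log K}.$$
We have $\log R\log K=o(z)$ and $Wz=K^{o(1)}$. Hence at least $K/(Wz)$ of these primes exceed $\sqrt K$. For each of them, the number $k$ in (7) has no prime factor $\le R$.

If $k$ has a bad divisor $f$, then $(f,W)=1$, and $q$ lies in one prescribed class modulo $Wf$. By (6), (2) and $\gamma<1$, the number of such $q$ is at most
$$\sum_{f\text{ bad}}\Big(\frac K{Wf}+1\Big)\ll\frac KW\,zLR^{\gamma-1}+zLK^\gamma=o\Big(\frac K{Wz}\Big).$$
So some $q$ remains. $\square$

### Step 5. Equidistribution modulo $k$

Fix $q,d,k$ as in Lemma 6. Then $k\le2K$, and $k$ is prime to $L$ and to every $p\in\mathcal P$. Since $abm\mid L$, we can define a reduced class $c'$ modulo $k$ by
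$$mac'\equiv b\pmod k.$$
Let $\mathcal E'$ be the event that $\mathcal E$ holds and $N\equiv c'\pmod k$. By orthogonality,
$$\Pr(\mathcal E')=\frac1{h\varphi(L)\varphi(k)}\sum_{\zeta^h=1}\ \sum_{\chi\bmod L}\ \sum_{\chi'\bmod k}\overline{\chi(c)\chi'(c')}\ \mathbb E\,\zeta^{|T|}(\chi\chi')(N).$$
The terms with $\chi'$ principal contribute exactly $\Pr(\mathcal E)/\varphi(k)$.

Suppose $\chi'$ is not principal. The primitive character inducing $\chi\chi'$ has conductor $d'f$, where $d'\mid L$, $f\mid k$ and $f>1$. By Lemma 6, $f>R$ and $f$ is not bad. So this primitive character is not biased. It agrees with $\chi\chi'$ on $\mathcal P$, and therefore
$$\sum_{p\in\mathcal P}\big(1-\operatorname{Re}\zeta(\chi\chi')(p)\big)\ge|\mathcal P|/2 .$$
By (4), the corresponding expectation has absolute value at most $e^{-t/4}$. Together with (5), this gives
$$\Pr(\mathcal E')\ge\frac1{4hLK}-e^{-t/4}.$$

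By Chernoff's inequality, $|T|$ differs from $t$ by more than $\varepsilon t$ with probability at most $2e^{-\varepsilon^2t/3}$. So by (2), with probability at least $K^{-2}$,
$$\mathcal E'\text{ holds}\quad\text{and}\quad(1-\varepsilon)t\le|T|\le(1+\varepsilon)t. \tag{8}$$
Each individual set $T$ satisfying (8) has probability at most $\rho^{(1-\varepsilon)t}$. The number of such sets is therefore at least
$$K^{-2}\rho^{-(1-\varepsilon)t}\ge z^{((1-\beta-6\varepsilon)(1-\varepsilon)-o(1))t}. \tag{9}$$

### Step 6. Conclusion

For each $T$ satisfying (8), put $w=Nq$. Since $q>z$, these numbers are distinct, squarefree and composite. Each has $|T|+1$ prime factors, which is odd because $h$ is even.

We have $w\equiv cq\equiv w_0\pmod L$, so $w\equiv u\pmod M$. Since $c\equiv1\pmod M$, also $q\equiv u\pmod M$.

If $p\in T$, then $p-a\mid L$ and $(p-a)_M\mid mu-b$. So $p-a\mid mw-b$ by (3).

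For the prime $q$, condition (1) gives $d_M=(q-a)_M\mid mu-b$. So $d\mid mw-b$ by (3). Also
$$mw=mNq\equiv mc'a\equiv b\pmod k .$$
As $(d,k)=1$, it follows that $q-a\mid mw-b$. Thus $w$ has all the required properties.

Finally, $w\le Kz^{(1+\varepsilon)t}\le z^{(1+2\varepsilon)t}$. The last expression is a continuous, increasing and unbounded function of $z$. Given a large $X$, we may therefore choose $z$ to make it equal to $X$. By (9), the number of $w\le X$ obtained is at least
$$X^{(1-\beta-6\varepsilon)(1-\varepsilon)/(1+2\varepsilon)-o(1)}.$$
Since $\varepsilon$ can be arbitrarily small, Proposition 4 follows. $\blacksquare$

## 4. Smooth shifted primes with a congruence condition

Lichtman's theorem on smooth shifted primes [Li, Theorem 1.1] carries no congruence condition, so we prove the version we need.

Suppose that
$$a\ne0,\quad 2a\mid M,\quad(u,M)=1,\quad g=(u-a,M),\quad\text{every prime factor of }M\text{ divides }M/g. \tag{10}$$
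Then $(g,a)=1$. Comparing the exponents of each prime dividing $M$ gives
$$(v-a)_M=g\quad\text{for every } v>a\text{ with }v\equiv u\pmod M. \tag{11}$$

**Proposition 7.** *Assume (10), and let $\beta>\beta_0$. Then there are at least $x^{1-o(1)}$ primes $p\in(x/2,x]$ with $(p-a)_M=g$ and $P^+(p-a)\le x^\beta$.*

*Proof.* We may assume $\beta<1/3$. Since $\beta\sqrt e>15/32$, we can fix $\kappa,\eta>0$ such that
$$\kappa+3\eta<\frac1{32},\qquad 2\log\frac\sigma\beta<1,\qquad\text{where }\sigma=\frac12-\kappa. \tag{12}$$
Let $0<\delta<\eta/20$ be a small constant, to be chosen at the end. Implied constants may depend on $a,M,\beta,\kappa,\eta$, but not on $\delta$ unless this is indicated. We take $x$ large in terms of all of these, including $\delta$.

*Setup.* Let
$$\mathcal A=\{(p-a)/g:\ x/2<p\le x,\ (p-a)_M=g\},$$
and let $A(d)$ be the number of elements of $\mathcal A$ divisible by $d$. Put $\Pi=\pi(x)-\pi(x/2)$ and $\Delta(n)=E(x;n)-E(x/2;n)$. For $(d,M)=1$, inclusion–exclusion gives
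$$A(d)=\frac{c_0\Pi}{\varphi(d)}+\sum_{\substack{e\mid M\\(e,a)=1}}\mu(e)\Delta(ged),\qquad c_0=\sum_{\substack{e\mid M\\(e,a)=1}}\frac{\mu(e)}{\varphi(ge)}. \tag{13}$$
Taking $d=1$, and using (11) and the prime number theorem for fixed progressions, we get $c_0\ge1/\varphi(M)>0$. By Brun–Titchmarsh,
$$A(d)\ll\Pi/\varphi(d)\qquad(d\le x^{3/5},\ (d,M)=1). \tag{14}$$
We also use the standard estimate
$$\sum_{n\le Y,\ (n,M)=1}\frac1{\varphi(n)}=C_M\log Y+O(1)\qquad(Y\ge1), \tag{15}$$
where $C_M>0$ depends only on $M$.

Below, $\sum_l$ denotes a sum over triples of primes $(r,s_1,s_2)$ with
$$x^\kappa<r\le2x^\kappa,\qquad x^{\kappa/2}<s_1,s_2\le2x^{\kappa/2},$$
and $l=rs_1s_2$. Put $H=\sum_l1/l\asymp(\log x)^{-3}$. Since $\varphi(l)\varphi(n)\le\varphi(ln)\le l\varphi(n)$, we have $\varphi(ln)=(1+o(1))\,l\varphi(n)$ uniformly in $l$ and $n$.

Let $I$ and $I^+$ be the sets of integers prime to $M$ in the intervals
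$$[x^{\sigma-\delta},x^{\sigma+\delta}]\quad\text{and}\quad[x^{\sigma-\delta}/(24g),\,2x^{\sigma+\delta}]$$
respectively. Let $f_0(n)=1$, and let $f_1$ be the indicator function of $P^+(n)>x^\beta$. We claim that for $f\in\{f_0,f_1\}$ and $J\in\{I,I^+\}$,
$$\Sigma(f,J):=\sum_l\sum_{n\in J}f(n)A(ln)=c_0\Pi H\Big(\sum_{n\in I}\frac{f(n)}{\varphi(n)}+O(\delta^{3/2}\log x)\Big). \tag{16}$$

*Most $n$ have a convenient small factor.* For $j\ge0$ put $\Lambda_j=2^jx^{6\delta}$, and consider those $j$ with $\Lambda_j\le x^\eta$. Let $G_j$ be the set of products $\ell n_1$ in which

- $\ell$ is a prime in $(\Lambda_j,2\Lambda_j]$;
- $x^{\sigma-\delta}/\Lambda_j\le n_1\le x^{\sigma+\delta}/(2\Lambda_j)$;
- $n_1$ is prime to $M$ and has no prime factor in $(\Lambda_0,2\Lambda_j]$.

Here $\ell$ is the least prime factor of $\ell n_1$ exceeding $\Lambda_0$. So the representation is unique, and the sets $G_j$ are disjoint. Their union $G$ is contained in $I$.

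Every $n\in I^+\setminus G$ has at least one of the following properties:

(i) $n$ lies outside $[2x^{\sigma-\delta},x^{\sigma+\delta}/2]$;

(ii) $n$ has no prime factor in $(x^{6\delta},x^\eta]$;

(iii) $n$ is divisible by a product of two primes, possibly equal, from the same interval $(\Lambda_j,2\Lambda_j]$.

By (15), the integers of type (i) contribute $O(1)$ to $\sum1/\varphi(n)$. Consider an interval $(Y,2Y]$ with $Y\ge x^{1/3}$. It contains $O(\delta Y)$ integers of type (ii), by the upper bound sieve. The number of type (iii) in it is
$$\ll Y\sum_j(\log\Lambda_j)^{-2}\ll \frac Y{\delta\log x}\ll\delta Y.$$
By Cauchy–Schwarz and $\sum_{n\le2Y}(n/\varphi(n))^2\ll Y$, these two types contribute $O(\delta^{1/2})$ to $\sum1/\varphi(n)$ over $(Y,2Y]$. The set $I^+$ is covered by $O(\delta\log x)$ such intervals. Thus
$$\sum_{n\in I^+\setminus G}\frac1{\varphi(n)}\ll\delta^{3/2}\log x. \tag{17}$$

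*The error terms on $G$.* For each $j$, and each $e\mid M$ with $(e,a)=1$, we have
$$\sum_l\sum_{n\in G_j}f(n)\Delta(geln)\ll_\delta\frac x{(\log x)^{10}}. \tag{18}$$
To see this, note that $f(\ell n_1)=f(n_1)$, and that $n_1,\ell,r,s_1,s_2$ range independently. Apply (D), at $x$ and at $x/2$, to the four variables $gen_1,\ r\ell,\ s_1,\ s_2$, with
$$\varepsilon=2\delta,\qquad Q=M^2x^{\sigma+\delta}/\Lambda_j,\qquad R=4x^\kappa\Lambda_j,\qquad S=2x^{\kappa/2}.$$
The coefficients are bounded by the divisor function, and the moduli are prime to $a$. The size conditions hold for large $x$ because
$$QR\ll x^{1/2+\delta},\qquad QS^2\ll x^{1/2-5\delta},\qquad S^2<R\le4x^{\kappa+\eta}.$$
This proves (18).

There are $O(\log x)$ values of $j$, and $\Pi H\asymp x/(\log x)^4$. So (13) and (18) give
$$\sum_l\sum_{n\in G}f(n)A(ln)=(1+o(1))\,c_0\Pi H\sum_{n\in G}\frac{f(n)}{\varphi(n)}+o(\Pi H).$$
For $n\in I^+$ we have $ln\le16x^{1/2+\kappa+\delta}\le x^{3/5}$. Hence (14) and (17) bound the terms with $n\notin G$, and (16) follows.

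*Counting smooth values.* The sum $\Sigma(f_0,I)$ counts factorizations
$$(p-a)/g=rs_1s_2\,n\,n'$$
of elements of $\mathcal A$ with $n\in I$. Since $x/3\le p-a\le2x$ and $x^{2\kappa}<l\le8x^{2\kappa}$, each such factorization has $n'\in I^+$.

If $P^+(p-a)>x^\beta$, then $f_1(n)=1$ or $f_1(n')=1$. So the number of these factorizations with $P^+(p-a)\le x^\beta$ is at least
$$\Sigma(f_0,I)-\Sigma(f_1,I)-\Sigma(f_1,I^+). \tag{19}$$
By (15), $\sum_{n\in I}1/\varphi(n)=2C_M\delta\log x+O(1)$. By (15) and Mertens' theorem,
$$\sum_{n\in I}\frac{f_1(n)}{\varphi(n)}\le\sum_{x^\beta<\ell\le x^{\sigma+\delta}}\frac{2C_M\delta\log x+O(1)}{\ell-1}=\Big(\log\frac{\sigma+\delta}\beta+o(1)\Big)2C_M\delta\log x .$$
By (16), the quantity (19) is therefore at least
$$2c_0C_M\,\Pi H\,\delta\log x\,\Big(1-2\log\frac{\sigma+\delta}\beta-O(\delta^{1/2})\Big).$$
By (12), the last factor exceeds a positive constant once $\delta$ is small enough. We obtain $\gg_\delta x/(\log x)^3$ factorizations. Each prime $p$ accounts for at most $x^{o(1)}$ of them, by the divisor bound. This proves the proposition. $\blacksquare$

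**Using (D′) instead of (D).** Result (D) was used only for (18). If $\beta>10/(21\sqrt e)$, we can replace $1/32$ by $1/42$ in (12). Apply (D′) to the variables $l\ell$ and $gen_1$, with
$$\varepsilon=\delta/100,\qquad Q_1=16x^{2\kappa}\Lambda_j,\qquad Q_2=M^2x^{\sigma+\delta}/\Lambda_j .$$
Each value of $l\ell$ occurs at most $24$ times. We have
$$Q_1Q_2^2\ll x^{1-4\delta},\quad Q_1^{12}Q_2^7\ll x^{7/2+17\kappa+7\delta+5\eta},\quad Q_1^{20}Q_2^{19}\ll x^{19/2+21\kappa+19\delta+\eta}.$$
Since $21\kappa<1/2-63\eta$ and $\delta<\eta/20$, the conditions of (D′) hold, and (18) follows. So for $\beta>10/(21\sqrt e)=0.28882\ldots$, Proposition 7 does not depend on [Li].

## 5. Proofs of the theorems

**Corollary 8.** *Assume (10). Let $b\neq0$ and $m\ge1$ satisfy $2abm\mid M$ and $g\mid mu-b$. Then there are at least $X^{1-\beta_0-o(1)}$ squarefree composite $w\le X$, with $w\equiv u\pmod M$ and with an odd number of prime factors, such that*
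$$(p-a)_M=g\quad\text{and}\quad p-a\mid mw-b\qquad\text{for every prime }p\mid w.$$

*Proof.* By (11), the integers $a,b,m,M,u$ are admissible. Let $\mathcal S$ be the set of primes $p>a$ with $(p-a)_M=g$. By (11), it contains every prime $p>a$ with $p\equiv u\pmod M$. By Proposition 7, Proposition 4 applies to $\mathcal S$ for every $\beta\in(\beta_0,1/2)$. Let $\beta$ decrease to $\beta_0$. $\square$

**Proof of Theorem 1.** Apply Corollary 8 with
$$a=b=-1,\qquad m=1,\qquad M=\alpha^2,\qquad u=\alpha-1 .$$
Then $g=\alpha=mu-b$, and the hypotheses hold. Every resulting $w$ satisfies the elliptic Carmichael condition. Finally, $1-\beta_0=0.71568\ldots>0.7156$. $\blacksquare$

**Proof of Theorem 2.** For part 1, take $m=1$ and $M=(2ab)^2$. Choose $u\not\equiv0,a\pmod\ell$ for each odd prime $\ell\mid ab$. If $a$ is even, also take $u$ odd; then $g=1$. If $a$ and $b$ are both odd, also take $u\equiv a+2\pmod4$; then $g=2$, which divides $u-b$. In either case Corollary 8 applies and gives the result.

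For parts 2 and 3, let the residue class have modulus $M_0$. We claim that it contains a squarefree positive integer $n_0$ such that

- $p-a\mid n_0-b$ for all primes $p\mid n_0$;
- $n_0$ has a prime factor $u\nmid2abM_0$.

In part 2 this holds because only finitely many squarefree integers have all their prime factors dividing $2abM_0$. In part 3, take $n_0$ to be a large prime in the class, by Dirichlet's theorem.

Since $u\mid n_0$ and $u\nmid b$, we have $u\nmid n_0-b$. In particular $n_0\ne b$. Put
$$m=n_0/u,\qquad M=\big(2abmM_0(n_0-b)\big)^2 .$$
Then $(u,M)=1$, and $g=|u-a|$ divides $n_0-b=mu-b$. Also $M/g$ is a multiple of $\sqrt M$. So Corollary 8 applies.

For each $w\le X/m$ that it provides, put $n=mw$. This number is squarefree and composite, since $(w,M)=1$ and $m\mid M$. It satisfies $n\equiv n_0\pmod M$, so it lies in the given class. If $p\mid w$, then $p-a\mid n-b$ by the corollary. If $p\mid m$, then $p-a$ divides both $n_0-b$ and $M$, so again $p-a\mid n-b$. $\blacksquare$

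**Proof of Theorem 3.** Take $b=u=a$ and $m=1$. Then $mu-b=0$, so the data are admissible. Apply Proposition 4 with $\mathcal S$ the set of primes congruent to $a$ modulo $M$. $\blacksquare$

## References

[AGP] W. R. Alford, A. Granville and C. Pomerance, *There are infinitely many Carmichael numbers*, Ann. of Math. 139 (1994), 703–722.

[BH] R. C. Baker and G. Harman, *Shifted primes without large prime factors*, Acta Arith. 83 (1998), 331–361.

[EPT] A. Ekstrom, C. Pomerance and D. S. Thakur, *Infinitude of elliptic Carmichael numbers*, J. Aust. Math. Soc. 92 (2012), 45–60.

[Er] P. Erdős, *On pseudoprimes and Carmichael numbers*, Publ. Math. Debrecen 4 (1956), 201–206.

[Fr] J. B. Friedlander, *Shifted primes without large prime factors*, in Number Theory and Applications (Banff, 1988), Kluwer, 1989, 393–401.

[Ga] P. X. Gallagher, *A large sieve density estimate near $\sigma=1$*, Invent. Math. 11 (1970), 329–339.

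[Ha] G. Harman, *Watt's mean value theorem and Carmichael numbers*, Int. J. Number Theory 4 (2008), 241–248.

[IK] H. Iwaniec and E. Kowalski, *Analytic Number Theory*, AMS Colloquium Publications 53, 2004.

[La] D. Larsen, *Carmichael numbers in all possible arithmetic progressions*, arXiv:2504.09056.

[Li] J. D. Lichtman, *Primes in arithmetic progressions to large moduli, and shifted primes without large prime factors*, arXiv:2211.09641.

[Lin] Yu. V. Linnik, *A remark on the least quadratic non-residue*, Dokl. Akad. Nauk SSSR 36 (1942), 119–120.

[LZ] S. Li and Z. Zhuang, *Coprime pairs with equal sum of divisors, assuming smooth shifted primes*, arXiv:2610.15674.

[Ma] J. Maynard, *Primes in arithmetic progressions to large moduli I: fixed residue classes*, Mem. Amer. Math. Soc. 306 (2025); arXiv:2006.06572.

[MV] H. L. Montgomery and R. C. Vaughan, *The exceptional set in Goldbach's problem*, Acta Arith. 27 (1975), 353–370.

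[OA] OpenAI, *Weighted dilation graphs, smooth shifted primes and totient fibers*, preprint, 24 September 2026, github.com/openai/math.

[Po] C. Pomerance, *A note on Carmichael numbers in residue classes*, arXiv:2101.09906.

[W1] T. Wright, *There are infinitely many elliptic Carmichael numbers*, Bull. Lond. Math. Soc. 50 (2018), 791–800; arXiv:1609.00231.

[W2] T. Wright, *Variants of Korselt's criterion*, arXiv:1411.6583.

[W3] T. Wright, *$(a,a)$-Carmichael numbers and greatest common divisors of $p-a$*, arXiv:2607.02738.

[Zh] Q.-Y. Zheng, *There are infinitely many $(-1,1)$-Carmichael numbers*, arXiv:2207.08641.
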